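# Seminorm control for polynomial ergodic averages of nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to multiplicity, which box seminorms control a polynomial multiple ergodic average in all actions of a torsion-free nilpotent group. The bounds are polynomial and need no ergodicity. This extends the seminorm control theorem of Frantzikinakis and Kuca to nilpotent groups of any step, and strengthens the known estimates for $\mathbb Z^D$-actions. For linearly independent polynomials we deduce that the rational Kronecker factors are characteristic, which proves two conjectures of Koutsogiannis, Kuca and Sun.

## 1. Introduction

Transformations are invertible and measure preserving on a standard probability space $(X,\mu)$. We identify them with the operators $Tf=f\circ T$, and write $\mathcal I(\cdot)$ for invariant $\sigma$-algebras. The symbol $\mathbb E_n$ denotes the limit of averages along Følner sequences.

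For finitely generated subgroups $H_1,\dots,H_s$ of an abelian group acting on $X$, the *box seminorm* is defined by
$$\|f\|_{H_1,\dots,H_s}^{2^s}=\mathbb E_{\mathbf h\in H_1\times\dots\times H_s}\int\Delta_{\mathbf h}f\,d\mu,\qquad \Delta_{\mathbf h}f=\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}h_1^{\omega_1}\cdots h_s^{\omega_s}f,$$
where $\mathcal C$ is complex conjugation. In a subscript, $T$ stands for $\langle T\rangle$ and $H^{\times s}$ for $s$ copies of $H$. Thus $\|f\|_{T^{\times s}}$ is the Gowers–Host–Kra seminorm.

The basic object is the average
$$\mathbb E_n\,T_1^{p_1(n)}f_1\cdots T_\ell^{p_\ell(n)}f_\ell,\qquad 0\ne p_j\in\mathbb Z[n],\quad p_j(0)=0.\tag{1}$$

### Previous results

**Commuting transformations.** Frantzikinakis and Kuca proved that (1) is controlled by $\|f_i\|_{T_i^{\times s}}$ when the $p_j$ are pairwise linearly independent [FK1]. The main theorem of [FK2] allows arbitrary $p_j$. It assumes that $\mathcal I(T_j^aT_k^{-b})=\mathcal I(T_j)\cap\mathcal I(T_k)$ for every pair $j\neq k$ with $p_j/a=p_k/b$ and $a,b$ coprime. Donoso, Koutsogiannis, Kuca, Sun and Tsinas [DKKST2] gave estimates without ergodicity assumptions. There the seminorm of $f_i$ also involves directions from proportional pairs not containing $i$.

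**Polynomials $g_0,\dots,g_\ell$ with values in $\mathbb Z^D$.** Donoso, Ferré Moragues, Koutsogiannis and Sun [DFKS] obtained control by a box seminorm of $f_0$ along the *leading* coefficients of the differences $g_0-g_j$. Quantitative versions are in [KKL, DKKST1]. Koutsogiannis, Kuca and Sun [KKS] obtained control along the groups generated by *all* coefficients of $g_j-g_k$, but they need *all pairs* $j\ne k$. With this they proved the joint ergodicity conjecture of [DKS].

**Nilpotent groups.** Bergelson and Leibman [BL1] treated two linear iterates. Seminorm control of (1) is proved in [KKS] for 2-step groups and polynomials of distinct degrees. That paper conjectures joint ergodicity and popular differences for all nilpotent groups and all independent polynomials [KKS, Conjectures 1.7 and 1.10].

### New results

Every finitely generated torsion-free nilpotent group embeds in a group $UT_D(\mathbb Z)$ of upper unitriangular matrices. Actions need not be faithful.

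**Theorem A.** *Let $G\le UT_D(\mathbb Z)$. Let $g_0,\dots,g_\ell:\mathbb Z^m\to G$ have polynomial entries of degree at most $d$, with $g_j(0)=e$, and put*
$$K_j=\langle g_0(n)^{-1}g_j(n):n\in\mathbb Z^m\rangle\qquad(1\le j\le\ell).$$
*Let $A_1,\dots,A_r$ be subgroups of one abelian subgroup of $G$. The following are equivalent.*

*(i) Every $K_j$ contains a finite-index subgroup of some $A_i$.*

*(ii) There are $s$ and $C$ such that, for every action of $G$ and all 1-bounded $f_0,\dots,f_\ell$,*
$$\Big|\mathbb E_n\int\prod_{j=0}^\ell g_j(n)f_j\,d\mu\Big|\le C\,\|f_0\|_{A_1^{\times s},\dots,A_r^{\times s}}^{1/C}.$$

*When these hold, $s$ can be chosen to depend only on $D,d,\ell,m$.*

For abelian $G$ we may take $A_j=K_j$. This uses all coefficients and only the pairs $(0,j)$, so it improves the estimates of both [DFKS] and [KKS]. In that case $s$ and $C$ depend only on $d,\ell,m$: apply the theorem to the polynomials whose coefficients are free generators.

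**Theorem B.** *Let $T_1,\dots,T_\ell$ generate a nilpotent group, and fix $i$. Let $J$ be the set of $j\ne i$ for which $p_j$ is proportional to $p_i$. For $j\in J$ write $p_i/a_j=p_j/b_j$ with $a_j,b_j$ coprime, and put $S_j=T_i^{a_j}T_j^{-b_j}$. Suppose that the $T_j$ with $j\in J\cup\{i\}$ commute. Then, for 1-bounded functions,*
$$\Big\|\mathbb E_n\prod_{j=1}^\ell T_j^{p_j(n)}f_j\Big\|_{L^2}\le C\,\|f_i\|_{T_i^{\times s},\,(S_j^{\times s})_{j\in J}}^{1/C}.$$
*Here $s$ depends only on $\ell$, the degrees and the nilpotency step, and $C$ only on the polynomials and the step.*

*If $\mathcal I(S_j)\subseteq\mathcal I(T_i)$ for all $j\in J$, and in particular if $J=\emptyset$, the right side is at most $C\|f_i\|_{T_i^{\times\ell s}}^{1/C}$.*

Theorem B contains the main theorem of [FK2] and the nilpotent estimate of [KKS]. It covers pairwise independent polynomials in every nilpotent group.

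For example, the average of $T_1^{n^2}f_1\cdot T_2^{n^2}f_2\cdot T_3^{n^2+n}f_3$ is controlled by $\|f_3\|_{T_3^{\times s}}$ in every nilpotent system. In [FK2] this requires commutativity and an ergodicity assumption on $T_1T_2^{-1}$.

Let $\mathcal K_{\rm rat}(T)=\bigvee_r\mathcal I(T^r)$ be the rational Kronecker factor.

**Theorem C.** *Let $T_1,\dots,T_\ell$ generate a nilpotent group, and let $p_1,\dots,p_\ell\in\mathbb Z[n]$ be linearly independent with zero constant terms. Then (1) is unchanged when each $f_j$ is replaced by $E(f_j\mid\mathcal K_{\rm rat}(T_j))$. Consequently:*

*(a) If every $T_j$ is totally ergodic, then (1) equals $\prod_j\int f_j\,d\mu$.*

*(b) For every measurable set $Y$ and every $\varepsilon>0$, the set of $n$ with*
$$\mu\big(Y\cap T_1^{-p_1(n)}Y\cap\dots\cap T_\ell^{-p_\ell(n)}Y\big)>\mu(Y)^{\ell+1}-\varepsilon$$
*is syndetic.*

Parts (a) and (b) are the two conjectures of [KKS], the second with the usual assumption of zero constant terms.

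We do not optimise $s$; see [Li] for its optimal value in a commuting example. We also do not decide whether the last assertion of Theorem B holds without commutativity inside $J\cup\{i\}$.

### Method

We use PET induction [Be, Le1, Wa] and the replacement of functions by dual functions [PP, Fr], called stashing in [Ma]. Using the structure of a function to change its iterate is an idea from the seminorm smoothing of [FK1, FK2].

The new ingredient is to run PET with *nonlinear triangular changes of variables* in place of translations. These still generate a nilpotent group, so the induction terminates. We choose them so that every new iterate lies in a prescribed normal subgroup. Repeating this reduces Theorem A to the abelian case (§3), which is treated by a similar argument (§4). Theorem C also uses P. Hall's theorem on simple modules of nilpotent groups.

## 2. Families and two operations on them

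### 2.1. Preliminaries

We use the following standard properties of box seminorms [Ho, DKS, FK2].

- **(B1)** The seminorm is symmetric in the $H_i$. It does not decrease if a group is added, or if $H_i$ is replaced by $H_i'$ with $\mathcal I(H_i)\subseteq\mathcal I(H_i')$, for instance by a subgroup.
- **(B2)** $\|f\|_{H_1,\dots,H_k,H_1',\dots,H_s'}^{2^{k+s}}=\mathbb E_{\mathbf h\in H_1\times\dots\times H_k}\|\Delta_{\mathbf h}f\|_{H_1',\dots,H_s'}^{2^s}$.
- **(B3)** If $s\ge2$ and each $H_i'\le H_i$ has index at most $K$, then $\|f\|_{H_1',\dots,H_s'}\le K^s\|f\|_{H_1,\dots,H_s}$.

Put $U=UT_D(\mathbb Q)$. By co-induction, every action of $G$ is a factor of the restriction to $G$ of an action of $U$. So in §§2–4 we assume that $U$ acts. In those sections all functions are real and 1-bounded.

A *rational group* is a subgroup $M=\exp\mathfrak m$ of $U$, where $\mathfrak m$ is a Lie algebra over $\mathbb Q$. A *polynomial map* is an element $q\in UT_D(\mathbb Q[n_1,\dots,n_m])$. It is *$M$-valued* if $q(\mathbb Z^m)\subseteq M$. We always average over integer points, but we take images over complex points:
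$$\operatorname{Im}q:=q(\mathbb C^m).$$

The values of finitely many polynomial maps at integer points lie in a finitely generated nilpotent group. Hence, by Walsh's theorem [Wa, ZK], the limit $\mathbb E_n\prod_jq_j(n)f_j$ exists in $L^2$ and does not depend on the Følner sequence. By the Fubini principle of [BL2], it can be computed as an iterated limit, with the variables in any order.

Given an ordering of the variables, a *triangular map* has the form $x_i\mapsto x_i+P_i(x_1,\dots,x_{i-1})$ with rational polynomials $P_i$. It is *integral* if the $P_i$ have integer coefficients. Our averages are invariant under integral triangular changes of variables. Indeed, such a map is a composition of maps that each change one variable, and we may average over that variable first.

**Lemma 1.** *Finitely many triangular maps, for the same ordering, generate a nilpotent group. If $\psi$ is triangular, then $\psi^h(x)$ is polynomial in $(h,x)$.*

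*Proof.* Give the variables positive weights $w_1<w_2<\cdots$ such that, for each generator, $P_i$ has weighted degree less than $w_i$. Consider the finite-dimensional space of polynomials of weighted degree at most $\max w_i$. The group acts faithfully on it, and $F\circ\psi-F$ has smaller weighted degree than $F$. So the action is by unitriangular matrices, which proves both claims. ∎

A *family* is a finite list $Q$ of polynomial maps, called its *terms*, in the same variables and with $q(0)=e$. Define
$$[f]_Q=\sup_{(f_q)}\Big|\mathbb E_n\int f\prod_{q\in Q}q(n)f_q\,d\mu\Big|.$$
Write $Q\preceq R$ if there is $C\ge1$ such that $[f]_Q\le C[f]_R^{1/C}$ for all actions and all $f$. This relation is transitive.

For $q\in Q$, the *recentred family* $Q^q$ consists of $q^{-1}$ and the maps $q^{-1}q'$, where $q'$ runs over the other terms of $Q$.

The *size* of a family is the maximum of its number of terms, its number of variables and its degree. Each construction below produces families and seminorms whose size is bounded in terms of $D$ and the size of its input. This gives the asserted uniformity of $s$.

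### 2.2. Elimination

Let $Q_0$ be a nonempty subfamily of $Q$. Suppose that for each $q\in Q_0$ we have an action $(\phi_q^h)_{h\in\mathbb Z^p}$ on the variables by integral triangular maps, all for the same ordering. Adding parameters that act trivially, we may take $p$ to be the same for all $q$. Put
$$\kappa_q(h,n)=q(n)\,q(\phi_q^hn)^{-1},\qquad(\sigma_q^hF)(n)=\kappa_q(h,n)\,F(\phi_q^hn).$$

This defines an action $\sigma_q$ of $\mathbb Z^p$ on polynomial maps $F$. The same formula defines an action on the algebra of sequences generated by the sequences $n\mapsto g(n)f$ with $g$ polynomial. The latter action is multiplicative, fixes the sequence $q(n)f_q$, and preserves the positive functional
$$\Lambda(F)=\mathbb E_n\int F(n)\,d\mu .$$

**Lemma 2 (elimination).** *There are $k\ge1$, terms $q_1,\dots,q_k\in Q_0$, and words*
$$\tau_i=\beta_i\,\sigma_{q_i}^{h_i}\,\beta_i^{-1},\qquad\beta_i\text{ a word in }\tau_1,\dots,\tau_{i-1},$$
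*with the following property. Put $\gamma_\omega=\tau_k^{\omega_k}\cdots\tau_1^{\omega_1}$ for $\omega\in\{0,1\}^k$, and $F(n)=f\prod_{q\in Q\setminus Q_0}q(n)f_q$. Then*
$$\Big|\Lambda\Big(F\prod_{q\in Q_0}qf_q\Big)\Big|^{2^k}\le\mathbb E_{h_1,\dots,h_k}\Lambda\Big(\prod_\omega\gamma_\omega F\Big).\tag{2}$$
*Consequently*
$$Q\preceq\{\gamma_\omega e:\omega\ne0\}\cup\{\gamma_\omega q:\omega\in\{0,1\}^k,\ q\in Q\setminus Q_0\},\tag{3}$$
*a family in the variables $(h_1,\dots,h_k,n)$. If all the $\sigma_q^h$ commute, we may take $q_1,\dots,q_k$ to be an enumeration of $Q_0$.*

*Proof.* The operator $\sigma_q^h$ moves graphs of $U$-valued maps by
$$(n,g)\mapsto(n',\,q(n')q(n)^{-1}g),\qquad n'=\phi_q^{-h}n.$$
This map is triangular if the entries of $g$ come after $n$, ordered by distance from the diagonal. By Lemma 1 the $\sigma_q^h$ generate a nilpotent group $\Gamma$, and the maps in (3) are polynomial. Let $\Gamma=\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be the lower central series.

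Suppose that $\rho:\mathbb Z^p\to\Gamma$ is a homomorphism and that the 1-bounded sequence $F_1$ is $\rho$-invariant. Then $\Lambda(F_1F_2)=\Lambda(F_1\cdot\rho^hF_2)$. Averaging over a large box of $h$ and applying Cauchy–Schwarz gives
$$|\Lambda(F_1F_2)|^2\le\mathbb E_h\Lambda(F_2\cdot\rho^hF_2).\tag{4}$$

After $i$ steps, our expression will be the average over $h_1,\dots,h_i$ of $\Lambda$ applied to a product. The product consists of $\prod_{\omega\in\{0,1\}^i}\gamma_\omega F$ and some *factors* $\beta(qf_q)$, where $q\in Q_0$ and $\beta$ is a word in $\tau_1,\dots,\tau_i$. Such a factor is invariant under its *symmetry* $\rho^h=\beta\sigma_q^h\beta^{-1}$.

In one step we choose the symmetry $\rho$ of a factor and put $\tau_{i+1}=\rho^{h_{i+1}}$. We apply Cauchy–Schwarz in $h_1,\dots,h_i$, followed by (4). This deletes the factors with symmetry $\rho$. Every other factor $F'$ is replaced by two *descendants*, $F'$ and $\tau_{i+1}F'$. It remains to show that all factors can be deleted.

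Call symmetries $\rho,\rho'$ *$t$-close* if $\rho^h\equiv\rho'^h\pmod{\Gamma_t}$ for all values of all parameters. In that case $\rho'^h=\rho^hz$ with $z\in\Gamma_t$. Since $\tau=\rho^{h_{i+1}}$ commutes with $\rho^h$,
$$\tau\rho'\tau^{-1}\text{ is }(t+1)\text{-close to }\rho'.\tag{5}$$

We claim that any set of factors with pairwise $t$-close symmetries can be deleted, together with all descendants, using only symmetries $t$-close to theirs. We argue by downward induction on $t$.

If $\Gamma_t$ is trivial, one step suffices. Otherwise, split the set into classes under $(t+1)$-closeness, and delete the first class by induction. By (5), the descendants of each other class stay $(t+1)$-close to that class. So the number of classes has dropped, and we repeat. The case $t=1$ of the claim proves (2).

If the $\sigma_q^h$ commute, descendants have the same symmetry as their parent. One step for each term then suffices. ∎

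The form of the words gives the following polynomial identities, which therefore hold at complex points too.

**(S)** *If all $h_j$ vanish, then $\gamma_\omega q=q$. If all $h_j$ with $j\ne i$ vanish, then $\gamma_\omega e=\kappa_{q_i}(h_i,n)^{\omega_i}$.*

For a term $q$ put $E_q=\{q(n)q(n')^{-1}:n,n'\in\mathbb C^m\}$. This set is symmetric and contains $\operatorname{Im}q$.

**Lemma 3.** *Every nonempty $M$-valued family $Q$ satisfies $Q\preceq R$ for an $M$-valued family $R$ with the following property. The image of each term of $R$, and of each term of each $R^r$, contains $E_q$ for some $q\in Q$.*

*Proof.* Apply Lemma 2 with $Q_0=Q$ and $\phi_q^hn=n+h$. If $\omega_i\ne\omega_i'$, then by (S) the map $(\gamma_\omega e)^{-1}(\gamma_{\omega'}e)$ specialises to $\kappa_{q_i}^{\pm1}$. The image of the latter is $E_{q_i}$. ∎

### 2.3. Substitution

**Lemma 4 (substitution).** *If $Q^q\preceq R_q$ for every $q\in Q$, then*
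$$Q\preceq\{q(n)\,r(z_q):q\in Q,\ r\in R_q\},$$
*where the $z_q$ are disjoint blocks of new variables.*

*Proof.* Suppose that $|\mathbb E_n\int f\prod q(n)f_q\,d\mu|=\delta>0$, and fix $q$. Put
$$\Phi=\mathbb E_n\,q(n)^{-1}\Big(f\prod_{q'\ne q}q'(n)f_{q'}\Big).$$
Then $\delta=|\int f_q\Phi\,d\mu|$, so $\delta^2\le\int\Phi^2d\mu\le[\Phi]_{Q^q}$.

By hypothesis, there is a function $f_q'=\mathbb E_z\prod_{r\in R_q}r(z)g_r$, with 1-bounded $g_r$, such that $|\int f_q'\Phi\,d\mu|\gg\delta^{O(1)}$. Thus we may replace $f_q$ by $f_q'$ at polynomial cost. Do this for each $q$ in turn, and expand the averages. ∎

## 3. Descent to an abelian group

Fix $A_1,\dots,A_r$ as in Theorem A. Let $A$ be the exponential of the rational span of their logarithms. It is an abelian rational group.

Call a polynomial map *rich* if its image contains some $A_i$. Call a family rich if all its terms are.

**Lemma 5.** *Let $Q=(q_1,\dots,q_\ell)$. If each group $\langle q_j(\mathbb Z^m)\rangle$ contains some $A_i$, then $Q\preceq R$ for a rich family $R$.*

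*Proof.* Put $E_j=E_{q_j}$. The Zariski closures of the product sets $E_j^k$ are irreducible and increasing. They therefore stabilise at some $k\le\binom D2$, and the limit is an algebraic group. The constructible set $E_j^k$ contains a dense open subset of this group, so $E_j^{2k}$ is the whole group. Hence $E_j^{D^2}$ contains some $A_i$.

Say that a family has *level $N$* if the image of each term contains a product $E_{j_1}\cdots E_{j_N}$. We claim that every family of level 1 is $\preceq$ a family of level $N$. By Lemma 3 we may assume that its recentred families also have level 1. By induction they are $\preceq$ families of level $N-1$. Lemma 4 then gives level $N$, because the image of $q(n)r(z)$ is $\operatorname{Im}q\cdot\operatorname{Im}r$.

By Lemma 3, $Q$ is $\preceq$ a family of level 1, and hence $\preceq$ one of level $\ell D^2$. Since every $E_j$ contains $e$, such a family is rich by the pigeonhole principle. ∎

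Below, homomorphisms $\pi$ from a rational group to a rational vector space have the form (linear map)$\,\circ\log$. Thus $\pi q$ is an ordinary polynomial.

**Lemma 6 (linearisation).** *Let $Q$ be $M$-valued and let $\pi$ be such a homomorphism on $M$. Then $Q\preceq R$ for an $M$-valued family $R$ in variables $(y,u)$, with $u$ a single variable, in which every term $r$ has one of two types:*

1. *$\pi r=c(y)u+c'(y)$ with $c\ne0$;*
2. *$\pi r=0$, and $\operatorname{Im}r=\operatorname{Im}q$ for some $q\in Q$ with $\pi q=0$.*

*Proof.* Replace each $q(n)$ by $q(n+uv)$ and put $y=(n,v)$. This does not change $[f]_Q$. Now each term $r$ is of type 2, or else $\pi r$ depends on $u$. We shall preserve this dichotomy.

Let $t$ be the largest degree in $u$ of the polynomials $\pi r$. If $t\le1$ we are done. Otherwise, choose a nonzero coefficient $a(y)$ of $u^t$ that occurs, and let $Q_0$ consist of the terms with this coefficient. Apply Lemma 2 with the translations $u\mapsto u+h$. For $q\in Q_0$ and any $M$-valued $F$,
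$$\pi(\sigma_q^hF)(y,u)=\pi F(y,u+h)-t\,h\,a(y)u^{t-1}+O(u^{t-2}),$$
where $O(u^{t-2})$ denotes a polynomial of degree at most $t-2$ in $u$. The exponents in the word $\gamma_\omega$ sum to $h_\omega=\sum_i\omega_ih_i$, so
$$\pi(\gamma_\omega F)(y,u)=\pi F(y,u+h_\omega)-t\,h_\omega\,a(y)u^{t-1}+O(u^{t-2}).\tag{6}$$

Absorb the $h_i$ into $y$. If $\pi F$ depends on $u$, then so does $\pi(\gamma_\omega F)$, by (S). If $\pi F=0$ and $\omega\ne0$, then $\pi(\gamma_\omega F)$ has degree $t-1\ge1$ in $u$. So the dichotomy holds for the family (3).

By (6), the coefficient $a$ of $u^t$ has disappeared, and no new nonzero coefficient of $u^t$ has appeared. Induction on $t$ and on the number of distinct such coefficients finishes the proof. ∎

The next proposition is the main step.

**Proposition 7 (descent).** *Every rich family is $\preceq$ a rich $A$-valued family.*

*Proof.* A proper subalgebra of a nilpotent Lie algebra lies in an ideal of codimension one. So, by induction on dimension, it suffices to prove the following. If $Q$ is rich and $M$-valued, and $\pi:M\to\mathbb Q$ has kernel $L\supseteq A$, then $Q$ is $\preceq$ a rich $L$-valued family.

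By Lemma 3 we may assume that all $Q^q$ are rich. Apply Lemma 6 to each $Q^q$, and then Lemma 4. We get $Q\preceq P$, where each term of $P$ has the form
$$p=q(n)\,r(y_q,u_q),$$
with $q$ rich and $r$ of type 1 or 2. In type 2, $r$ is also rich.

Order the variables with all the $y_q$ first, then $n$, then all the $u_q$. For each $p$ we construct an integral triangular action $\phi_p$ such that $\kappa_p$ is rich and $L$-valued. Write $(y,u)=(y_q,u_q)$.

*Type 2.* Let $\phi_p^h$ translate $z=(y,u)$ by $h$. Then
$$\kappa_p=q(n)r(z)r(z+h)^{-1}q(n)^{-1}$$
is $L$-valued. At $n=0$, $h=-z$ it equals $r(z)$, so it is rich.

*Type 1.* Here $\pi p=\pi q(n)+c(y)u+c'(y)$. Define $\phi_p^h$ by
$$n\mapsto n+Bc(y)h,\qquad u\mapsto u-\frac{\pi q(n+Bc(y)h)-\pi q(n)}{c(y)},$$
leaving the other variables fixed. By Taylor's formula the quotient is a polynomial. Both formulas have integer coefficients if the positive integer $B$ is sufficiently divisible. They define an action by triangular maps. This action preserves $\pi p$, so $\kappa_p$ is $L$-valued.

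Suppose that $A_i\subseteq\operatorname{Im}q$, and let $a\in A_i$. Choose complex points $n,y$ with $q(n)=a$ and $c(y)\ne0$, and put $h=-n/(Bc(y))$. Then $\phi_p^h$ sends $n$ to $0$. It fixes $u$, because $\pi q(n)=\pi(a)=0=\pi q(0)$. At this point
$$\kappa_p=q(n)\,r(y,u)\,r(y,u)^{-1}q(0)^{-1}=a.$$
So $\kappa_p$ is rich.

Now eliminate all terms of $P$ by Lemma 2. The operators $\sigma_p^h$ preserve the set of $L$-valued maps, so the resulting terms $\gamma_\omega e$ are $L$-valued. For $\omega\neq0$ they are rich by (S). ∎

## 4. The abelian case

In this section all families are $A$-valued, and we write $A$ additively as a vector space over $\mathbb Q$.

Let $\mathcal V$ be a set of subspaces of $A$. Say that $Q$ is *controlled by $\mathcal V$* if there are $C$ and finitely generated groups $H_1,\dots,H_s\le A$ such that

- $[f]_Q\le C\|f\|_{H_1,\dots,H_s}^{1/C}$ for all actions and all $f$, and
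- the span of each $H_i$ contains a member of $\mathcal V$.

In that case choose linear maps $\lambda_i$ with $\lambda_i(\mathbb Z^p)=H_i$. By the definition of the box seminorm,
$$Q\preceq\Big\{\sum_i\omega_i\lambda_i(w_i):\omega\ne0\Big\}.\tag{7}$$
Each term on the right is linear, and its range over $\mathbb Q$ contains a member of $\mathcal V$.

Part (a) of the next lemma is Host's estimate [Ho].

**Lemma 8.** *Suppose that each $q\in Q$ has the form $q'(n)+\lambda_q(w)$ with $\lambda_q$ linear. Let $Q_0=(q_1,\dots,q_k)$ be a subfamily, and put $H_i=\lambda_{q_i}(\mathbb Z^p)$.*

*(a) If $Q_0=Q$, then $[f]_Q\le\|f\|_{H_1,\dots,H_k}$.*

*(b) If $Q\setminus Q_0$ is controlled by $\mathcal V$, then $Q$ is controlled by $\mathcal V\cup\{\operatorname{span}H_i:i\le k\}$.*

*Proof.* Use Lemma 2 with translations of $w$. The $\sigma_q^h$ commute, and $\gamma_\omega0=-\sum_i\omega_i\lambda_{q_i}(h_i)$. So (2) gives (a).

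For fixed $h_1,\dots,h_k$, each $\gamma_\omega q$ differs from $q$ by a constant. The $\Lambda$-term on the right of (2) is therefore at most $[\Delta_{\mathbf h}f]_{Q\setminus Q_0}$, where $\mathbf h=(-\lambda_{q_i}(h_i))_i$. Now (b) follows from Jensen's inequality and (B2). ∎

The next lemma is a concatenation result of the kind proved in [TZ, PP, KKL]. It has a short proof from Lemma 4.

**Lemma 9.** *Let $Q$ have terms $\lambda_j(y)w+c_j(y)$ for $1\le j\le k$, where $\lambda_j(y)$ is a matrix of polynomials and $w\in\mathbb Z^p$. Let $V_j$ be the span of all the vectors $\lambda_j(y)w$, and assume $V_j\neq 0$. Then $Q$ is controlled by $\{V_1,\dots,V_k\}$.*

*Proof.* Repeating a term, we may assume $k\ge2$. Let $H_j$ be the lattice in $V_j$ generated by the $\lambda_j(y)w$ with integer $y,w$.

*Step 1.* We claim that, for some $N_0$ and all $K\geq1$, the set of $(y_1,\dots,y_{N_0})$ with
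$$\Big[H_j:\sum_{i\le N_0}\lambda_j(y_i)\mathbb Z^p\Big]>K\tag{8}$$
has upper density $O(1/K)$. Densities here are iterated, with $y_1$ outermost.

First let $P\ne0$ be an integer polynomial of degree $t\ge1$, and let $\delta$ be the density of the periodic set $\{z:\nu\mid P(z)\}$. Choose an integer vector $v$ at which the top homogeneous part of $P$ takes a value $a\ne0$.

If $\delta>0$, then by averaging there is $z$ such that $\nu\mid P(z+xv)$ for $t+1$ integers $x$ in $[0,\lceil(t+1)/\delta\rceil)$. By Lagrange interpolation, $\nu$ divides $a$ times the Vandermonde determinant of these integers. Hence
$$\delta\ll_P\nu^{-1/t^2}.$$
This bound also holds for a nonzero constant $P$, with $t=1$.

Put $b=\dim V_j$. In a basis of $H_j$, the matrix $(\lambda_j(y_1)|\cdots|\lambda_j(y_b))$ has a $b\times b$ minor that is a nonzero polynomial. Let $P$ be a nonzero integer multiple of it with integer coefficients. Group the $y_i$ into consecutive $b$-tuples $z_0,\dots,z_{2t^2}$.

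The set where $P(z_0)=0$ has density zero. For any other $z_0$, the index in (8) is one of the finitely many divisors of $P(z_0)$, and it divides every $P(z_i)$. So the upper density in question is $O(\sum_{\nu>K}\nu^{-2})=O(1/K)$. Take $N_0$ large enough for every $j$.

*Step 2.* Let $R$ be the family $\{\sum_j\omega_j\lambda_j(y)w_j:\omega\ne0\}$. Applying Lemma 8(a) for each fixed $y$, and then Jensen's inequality, gives $Q\preceq R$.

Each recentred family of $R$ becomes $R$ after changing the signs of some $w_j$. So repeated use of Lemma 4 gives $R\preceq R_N$, where each term of $R_N$ is a sum of $N$ terms of $R$ in disjoint sets of variables. Take $N=kN_0$.

Once all the $y$-blocks are fixed, the terms of $R_N$ are linear. By the pigeonhole principle, the group of values of each term contains $\sum_{i\le N_0}\lambda_j(y_i)\mathbb Z^p$. Here the index $j$ and the $N_0$ distinct blocks $y_i$ depend only on the term.

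Average over the $y$-blocks in a fixed order. Step 1, Lemma 8(a), (B1) and (B3) give
$$[f]_{R_N}\le O(1/K)+K^s\|f\|_{H_{j_1},\dots,H_{j_s}},\qquad s=|R_N|.$$
Optimising $K$ proves the lemma. ∎

**Lemma 10.** *Let $V$ be a subspace of $A$. Suppose that every term of $Q$ has the form $q(n)+\lambda(w)$, where $\lambda$ is linear with range $V$ and $q$ is not $V$-valued. Then $Q$ is controlled by finitely many subspaces that strictly contain $V$.*

*Proof.* Write $A=V\oplus W$, and let $\pi$ be the projection onto $W$. Call a family *split* if its variables divide into blocks $z,w$ such that every term has the form $\rho(z)+\lambda(w)$. Here $\rho\ne0$ is $W$-valued and $\lambda$ is linear with range $V$.

*We first reduce to a split family.* For a term $q+\lambda$, choose a polynomial $\theta$ with $\lambda\theta=q-\pi q$. For sufficiently divisible $B$, use the integral triangular action
$$\phi^{(h,h')}(n,w)=\big(n+Bh,\ w+h'-\theta(n+Bh)+\theta(n)\big).$$
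The corresponding map $\kappa$ is $\pi q(n)-\pi q(n+Bh)-\lambda(h')$.

Eliminate all terms by Lemma 2, and let $\lambda_i$ be the linear part of the term used at step $i$. The $V$-component of $\gamma_\omega0$ is $-\sum_i\omega_i\lambda_i(h_i')$. Its $W$-component depends only on $n$ and the $h_i$, and for $\omega\ne0$ it is nonzero by (S). So the new family is split.

*We now linearise.* Run the proof of Lemma 6 on the split family, with two changes. Make the initial substitution only in $z$. Use the translations $(u,w)\mapsto(u+h,w+h')$ in place of $u\mapsto u+h$.

The $W$-components do not involve $w$ or the $h_i'$, and they still obey (6). If $F$ has $V$-component $\lambda(w)$, then $\gamma_\omega F$ has $V$-component
$$\lambda\Big(w+\sum_i\omega_ih_i'\Big)-\sum_i\omega_i\lambda_i(h_i').$$
This is linear in $(w,h_1',\dots,h_k')$. It has range $V$ if $\lambda$ does, and also if $\lambda=0$ and $\omega\ne0$. So, absorbing the $h_i'$ into $w$, the family stays split.

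We end with terms $c(y)u+c'(y)+\lambda(w)$, where $c\ne0$ is $W$-valued and $\lambda$ has range $V$. Apply Lemma 9 with $(u,w)$ as the linear variable. ∎

**Proposition 11.** *Every rich $A$-valued family $Q$ is controlled by $\{\operatorname{span}A_1,\dots,\operatorname{span}A_r\}$.*

*Proof.* By Lemma 3 we may assume that every family in the collection
$$\mathcal F=\{Q\}\cup\{Q^q:q\in Q\}$$
is rich. This collection is closed under recentring.

We maintain a finite set $\mathcal V$ of subspaces that controls every member of $\mathcal F$. We can start with the zero subspace alone, because $[f]_P\le\|f\|_{L^2}=\|f\|_{\{0\}}$ for every family $P$.

Suppose that some $V\in\mathcal V$ contains no $A_i$, and let $P\in\mathcal F$. By (7) and Lemma 4, $P$ is $\preceq$ a family with terms $p(n)+\lambda(w)$. Here $p$ is rich, and the range of $\lambda$ contains a member of $\mathcal V$.

A rich map is not $V$-valued. So Lemma 10 applies to the subfamily in which $\lambda$ has range exactly $V$. Every other range strictly contains $V$ or contains another member of $\mathcal V$. By Lemma 8, $P$ is controlled by $\mathcal V\setminus\{V\}$ together with finitely many subspaces strictly containing $V$.

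Doing this for all $P\in\mathcal F$, we can replace $V$ in $\mathcal V$ by finitely many subspaces of larger dimension. Treat in turn the offending subspaces of dimension $0,1,\dots,\dim A-1$. At the end, every member of $\mathcal V$ contains some $A_i$. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** Assume (i). By (B1) and (B3), we may shrink the $A_i$ by finite index so that each $K_j$ contains one of them. Splitting into real and imaginary parts, we may assume that the functions are real.

The left side of (ii) is at most $[f_0]_Q$, where $Q=(g_0^{-1}g_j)_{j=1}^\ell$. Lemma 5 and Propositions 7 and 11 give
$$[f_0]_Q\le C\|f_0\|_{H_1,\dots,H_s}^{1/C},$$
where each $H_k$ contains a finite-index subgroup of some $A_i$. Now (B1) and (B3) give (ii).

Conversely, suppose that $K=K_j$ contains no finite-index subgroup of any $A_i$. Let $G$ act on $\{\pm1\}^{G/K}$, with the uniform product measure, by permuting coordinates. Let $f_0=f_j$ be the coordinate at the coset $K$, and let all other functions be $1$. The left side of (ii) then equals $1$.

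For $\omega\ne0$, the tuples $\mathbf h\in A_1^s\times\dots\times A_r^s$ with $\prod_kh_k^{\omega_k}\in K$ form a subgroup of infinite index, which has density zero. Outside these finitely many subgroups, the coordinate $f_0$ occurs exactly once in $\Delta_{\mathbf h}f_0$. There we have $\int\Delta_{\mathbf h}f_0\,d\mu=0$. So the right side of (ii) vanishes for every $s$. ∎

**Proof of Theorem B.** Let $G$ be the universal nilpotent group of the given step on generators $T_1,\dots,T_\ell$ in which the $T_j$ with $j\in J\cup\{i\}$ commute. It is torsion-free [DK], so it embeds in some $UT_D(\mathbb Z)$.

Let $f_0$ be the complex conjugate of the limit (1). The square of its $L^2$ norm is $\mathbb E_n\int f_0\prod_jT_j^{p_j(n)}f_j\,d\mu$. Apply Theorem A with $f_i$ as the distinguished function. The relevant groups are the following.

- For $f_0$, the group $\langle T_i^{p_i(n)}:n\in\mathbb Z\rangle$ has finite index in $\langle T_i\rangle$.
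- For $j\in J$, the elements $T_i^{-p_i(n)}T_j^{p_j(n)}=S_j^{-p_i(n)/a_j}$ generate a finite-index subgroup of $\langle S_j\rangle$.
- For the other $j\ne i$, the vectors $(-p_i(n),p_j(n))$ span $\mathbb Q^2$. So the group generated by the $T_i^{-p_i(n)}T_j^{p_j(n)}$ has finite-index image in the abelianisation of $\langle T_i,T_j\rangle$. By nilpotency it has finite index in $\langle T_i,T_j\rangle$. In particular it contains a nonzero power of $T_i$.

Thus (i) holds for the commuting groups $\langle T_i\rangle$ and $\langle S_j\rangle$, $j\in J$. The last assertion follows from (B1). ∎

## 6. Proof of Theorem C

We reduce to polynomial phases, following the approach of [FKr, CFH]. The new point is to exclude relations between phases of noncommuting transformations.

### 6.1. Relations between phases

We use two known theorems.

- **Hall [Ha].** Every simple module over the integral group ring of a finitely generated nilpotent group is finite.
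- **Leibman [Le1].** Let $g_1(d),\dots,g_k(d)$ be products of powers $T^{p(d)}$, where the $T$ lie in a nilpotent group and the $p$ are integer polynomials with $p(0)=0$. If $\mu(Y)>0$, then $\int\prod_ig_i(d)1_Y\,d\mu>0$ for some $d\ge1$.

**Lemma 12.** *Let $F$ be a nilpotent group generated by $t_1,\dots,t_\ell$, and let $R=\mathbb Z[1/b][z^{\pm1}]$ with $b\geq1$. Let $N$ be an $R[F]$-module generated by elements $\xi_1,\dots,\xi_\ell$ such that, for every $j$,*
$$(t_j-1)^s\xi_j=0,\qquad\xi_j\in\sum_iR[F](t_i-1)\xi_i.$$
*Then $N=0$.*

*Proof.* Otherwise, passing to a quotient, we may assume that $N$ is simple. The ring $R[F]$ is a quotient of $\mathbb Z[F\times\mathbb Z^2]$. By Hall's theorem, $N$ is a finite vector space over some $\mathbb F_p$.

The group $F\times\mathbb Z^2$ acts on $N$ through a finite nilpotent group. Its Sylow $p$-subgroup is normal and has a nonzero fixed vector, so it acts trivially. Hence each $t_j$ has order prime to $p$ on $N$, and is semisimple. Therefore $(t_j-1)\xi_j=0$ for all $j$. The second relation now gives $\xi_j=0$, a contradiction. ∎

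Write $\mathbb T=\mathbb R/\mathbb Z$.

**Lemma 13.** *Let $T_j,p_j$ be as in Theorem C. Let $v_j:X\to\mathbb T$ be measurable, with $(T_j-1)^sv_j=0$. Define $P_{j,x}:\mathbb Z\to\mathbb T$ by*
$$P_{j,x}(0)=0,\qquad P_{j,x}(m+1)-P_{j,x}(m)=v_j(T_j^mx).$$
*Then the following holds for almost every $x$. If $\sum_jP_{j,x}(p_j(n))$ is rational for all $n$, then every $P_{j,x}$ takes only rational values.*

*Proof.* Suppose that the measurable set $Y$ where this fails has positive measure. We reduce all functions modulo $\mathbb Q$, so that they take values in the rational vector space $\mathbb R/\mathbb Q$. Put
$$L(t)=\sum_{1\le k<s}\frac{(-1)^{k-1}}k(t-1)^k,\qquad w_j=\sum_{0\le k<s}\frac{(1-T_j)^k}{k+1}\,v_j.$$
Thus $L(t)$ is the truncated logarithm, and formally $w_j=\frac{\log T_j}{T_j-1}v_j$. Expanding $(T_j^m-1)/(T_j-1)$ gives
$$P_{j,x}(m)=\sum_{0\le k<s}\frac{m^{k+1}}{(k+1)!}\,L(T_j)^kw_j(x).$$
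The formal derivative of this polynomial is $m\mapsto w_j(T_j^mx)$.

For $x\in Y$, the element $\sum_jP_{j,x}(p_j(n))$ of $\mathbb Q[n]\otimes\mathbb R/\mathbb Q$ is zero. Apply linear functionals on $\mathbb Q[n]$ that are dual to $p_1,\dots,p_\ell$. We obtain rational numbers $a_{jik}$, independent of $x$, such that
$$w_j-\sum_i\sum_{1\le k<s}a_{jik}L(T_i)^kw_i=0\quad\text{on }Y.\tag{9}$$

Let $F$ be the free nilpotent group on $t_1,\dots,t_\ell$ of the same step as $\langle T_1,\dots,T_\ell\rangle$. Let $b$ clear all denominators above, and let $R$ be as in Lemma 12. In the free $R[F]$-module on $\xi_1,\dots,\xi_\ell$, consider
$$\alpha_j=(t_j-1)^s\xi_j,\qquad\rho_j=\xi_j-\sum_i\sum_{1\le k<s}a_{jik}z^{-k}L(t_i)^k\xi_i.$$
By Lemma 12 these elements generate the whole module. So there is a finite set $\Phi\subset F$, containing $e$, with the following property. Each $t_j^m\xi_j$ with $0\le m<s$ is an $R$-linear combination of the $g\alpha_i$ and $g\rho_i$ with $g\in\Phi$.

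For $d\ge1$, specialise $z\mapsto d$, $t_j\mapsto T_j^d$ and $\xi_j\mapsto w_j$. Write $g(d)$ for the image of $g\in F$. Then $\alpha_j$ maps to $0$. Since $L(t^d)\equiv dL(t)$ modulo $(t-1)^s$, the element $\rho_j$ maps to the left side of (9).

It follows that $w_j(T_j^{dm}x)=0$, for all $j$ and $0\le m<s$, at almost every point of
$$Y_d=\{x:(g(d)1_Y)(x)=1\text{ for all }g\in\Phi\}\subseteq Y.$$
At such a point the derivative of $P_{j,x}$ has degree less than $s$ and has $s$ zeros. So every $P_{j,x}$ vanishes modulo $\mathbb Q$.

By Leibman's theorem, $\mu(Y_d)>0$ for some $d$. This contradicts the definition of $Y$. ∎

### 6.2. The limit formula

We use the following facts. An $s$-step nilsequence is a uniform limit of sequences $F(S^my)$, with $F$ continuous on an $s$-step nilsystem.

- **(N1)** A bounded function measurable for the Host–Kra factor $\mathcal Z_s(T)$ is an $L^1$-limit of uniformly bounded functions $f$ such that $(f(T^mx))_m$ is an $s$-step nilsequence for almost every $x$ [CFH, Proposition 3.1].
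- **(N2)** The shift-orbit closure of an $s$-step nilsequence is an inverse limit of minimal $s$-step nilsystems [HKM, HK].
- **(N3)** Let $(Y,S)$ be a minimal nilsystem, and let $r$ be a multiple of its number of connected components. Then $S^r$ is minimal and uniquely ergodic on each component [HK].
- **(N4)** A polynomial orbit in a connected nilmanifold $N/\Gamma$ is equidistributed if its projection to the torus $[N^\circ,N^\circ]\backslash N/\Gamma$ is [Le2]. Elements of $N$ act on this torus by unipotent affine maps. Their orbits are polynomial of degree at most $s$ if $N$ is $s$-step [FKr].

By Theorem B, we may replace each $f_j$ by $E(f_j\mid\mathcal Z_s(T_j))$ for some $s\ge1$. This does not change its projection to $\mathcal K_{\rm rat}(T_j)$. By (N1) we may then assume that $a_j(m)=f_j(T_j^mx)$ is an $s$-step nilsequence for almost every $x$.

**A countable set of phases.** Choose $\eta>0$ such that every polynomial $P:\mathbb Z\to\mathbb T$ of degree at most $s$ with $\sup_m|e^{2\pi iP(m)}-1|\le2\eta$ is constant. Such an $\eta$ exists because a nonconstant polynomial has an iterated difference that is a nonconstant arithmetic progression, and this cannot stay in a short arc.

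Let $\mathcal U_j$ be the countable $\mathbb Q(i)$-algebra generated by the $T_j^mf_j$ and their conjugates. For $u\in\mathcal U_j$ and $r\ge1$, put $v_{j,r,u}(x)=P(1)-P(0)$ if there is a polynomial $P$ of degree at most $s$ with
$$|u(T_j^{rm}x)-e^{2\pi iP(m)}|\le\eta\quad\text{for all }m.\tag{10}$$
Otherwise put $v_{j,r,u}(x)=0$.

This is well defined by the choice of $\eta$. It is measurable because the polynomials of degree at most $s$ form a compact set. When (10) holds we have $v_{j,r,u}(T_j^{rm}x)=P(m+1)-P(m)$. In particular, $(T_j^r-1)^sv_{j,r,u}=0$.

For $0\le b<r$, the integer polynomials
$$p_{j,r,b}(n)=\big(p_j(rn+b)-p_j(b)\big)/r$$
are linearly independent and vanish at $0$. Apply Lemma 13 to $T_j^r$, $p_{j,r,b}$ and $v_{j,r,u_j}$, for all of the countably many choices of $r,b,u_1,\dots,u_\ell$. Fix $x$ outside all the exceptional null sets.

**Equidistribution.** Let $\varepsilon>0$, and let $\Omega_j$ be the orbit closure of $a_j$. By (N2), $\Omega_j$ has a minimal $s$-step nilsystem factor $(Y_j,S_j)$ with a continuous function $F_j$ such that
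$$\sup_m|a_j(m)-F_j(S_j^my_j)|\le\varepsilon,$$
where $y_j$ is the image of $a_j$. Let $r$ be any common multiple of the numbers of components of the $Y_j$. Let $Y_{j,b}$ be the component containing $S_j^{p_j(b)}y_j$.

We claim that the sequence $(S_j^{p_j(rn+b)}y_j)_{j\le\ell}$ is equidistributed in $\prod_jY_{j,b}$. Suppose not. By (N4) and Weyl's theorem, there are characters $\chi_j$ of the tori of the $Y_{j,b}$, not all trivial, with the following property. The polynomials $P_j(m)=\chi_j(S_j^{rm+p_j(b)}y_j)\in\mathbb T$ satisfy
$$\sum_j\big(P_j(p_{j,r,b}(n))-P_j(0)\big)\in\mathbb Q/\mathbb Z\quad\text{for all }n.$$

Extend $e^{2\pi i\chi_j}$ by zero to $Y_j$, compose it with $S_j^{p_j(b)}$, and lift it to $\Omega_j$. This function is continuous. By Stone–Weierstrass, some $u_j\in\mathcal U_j$ satisfies (10) with $P=P_j$.

By the choice of $x$, each polynomial $P_j-P_j(0)$ takes only rational values, and hence finitely many values. But by (N3), $P_j$ has dense range when $\chi_j$ is nontrivial. This contradiction proves the claim.

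By the claim and (N3), the limiting Cesàro average of $\prod_ja_j(p_j(n))$ is within $O(\varepsilon)$ of
$$\frac1r\sum_{b=0}^{r-1}\prod_j\mathbb E_m\,a_j(rm+p_j(b)).$$
By the pointwise ergodic theorem, for almost every $x$ this is the value at $x$ of the periodic average
$$\mathcal E_r=\mathbb E_n\prod_jT_j^{p_j(n)}E(f_j\mid\mathcal I(T_j^r)).$$
Hence $\mathcal E_{k!}$ converges almost everywhere to (1) as $k\to\infty$. By martingale convergence, $\mathcal E_{k!}$ also converges in $L^2$ to $\mathbb E_n\prod_jT_j^{p_j(n)}E(f_j\mid\mathcal K_{\rm rat}(T_j))$. This proves the main assertion of Theorem C, and (a) follows.

**Proof of (b).** Choose $r$ such that, for every $j$, the function $E(1_Y\mid\mathcal I(T_j^r))$ is within $\varepsilon/(2\ell)$ of $E(1_Y\mid\mathcal K_{\rm rat}(T_j))$ in $L^1$. Apply the main assertion to the polynomials $p_j(rn)$, whose values are divisible by $r$. We get
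$$\mathbb E_n\,\mu\Big(Y\cap\bigcap_jT_j^{-p_j(rn)}Y\Big)\ge\int1_Y\prod_jE(1_Y\mid\mathcal I(T_j^r))\,d\mu-\frac\varepsilon2\ge\mu(Y)^{\ell+1}-\frac\varepsilon2.$$
The last step is Chu's inequality [Ch, Lemma 1.6]: $\int f\prod_{j=1}^\ell E(f\mid\mathcal A_j)\,d\mu\ge(\int f\,d\mu)^{\ell+1}$ for bounded $f\ge0$ and arbitrary sub-$\sigma$-algebras $\mathcal A_j$. The lower bound holds along every Følner sequence, so the set in (b) is syndetic. ∎
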